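# Finite squares for all regular ultrafilters on regular cardinals

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove in ZFC that the finite square principle $\square^{fin}_{\lambda,D}$ holds for every regular ultrafilter $D$ on every regular cardinal $\lambda$. Hence Conjecture 19 of Chang and Keisler is true at all regular cardinals, and their Conjecture 18 is true at a regular $\lambda$ whenever $2^\lambda=\lambda^+$. The same conclusions hold at a singular $\lambda$ satisfying $\square_\lambda$. The result is sharp in two respects. Relative to a supercompact cardinal, GCH is consistent with the failure of both conjectures at $\aleph_\omega$. Relative to a Mahlo cardinal, $\square^{fin}_{\aleph_1,D}$ can fail for a regular filter which is not an ultrafilter.

---

How much of the good behaviour of an ultrapower follows from the regularity of the ultrafilter alone? Keisler [K] showed that ultrapowers by good countably incomplete ultrafilters on $\lambda$ are $\lambda^+$-saturated, and so obtained his isomorphism theorem under GCH. Shelah [S1] later proved that theorem in ZFC. Both arguments use specially constructed ultrafilters. Chang and Keisler [CK] proposed that every regular ultrafilter $D$ on $\lambda$ has the following properties, for languages of size at most $\lambda$.

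> **Conjecture 18.** Elementarily equivalent models of size at most $\lambda$ have isomorphic ultrapowers modulo $D$.
>
> **Conjecture 19.** Every ultrapower $M^\lambda/D$ of an infinite model is $\lambda^{++}$-universal: each $N\equiv M$ of size at most $\lambda^+$ embeds elementarily into it.

Kennedy and Shelah [KS1] derived Conjecture 19, and also Conjecture 18 when $2^\lambda=\lambda^+$, from the transfer principle $(\aleph_1,\aleph_0)\to(\lambda^+,\lambda)$. Their proof passes through the principle $\square^{fin}_{\lambda,D}$ defined below. The main theorem of [KS2] lists model theoretic equivalents of this principle, and that paper shows that the principle can fail for a regular filter on $\aleph_\omega$. Kennedy, Shelah and Väänänen [KSV1] obtained failure for ultrafilters on singular cardinals above a strongly compact cardinal.

At a regular $\lambda$ the transfer principle follows from $\lambda^{<\lambda}=\lambda$, but it fails at $\aleph_1$ in Mitchell's model [M]. The closest earlier result in ZFC is in [KSV2]: at an uncountable regular $\lambda$, the principle $\square^{fin}_{\lambda,D}$ holds if $D$ is *doubly$^+$ regular*. That paper leaves the general case open and ends with two conjectures. The first is that the principle can fail for a regular filter generated by $\lambda$ sets on a regular $\lambda$. The second is a structural restriction on any regular ultrafilter on $\aleph_1$ for which it fails.

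We show that at a regular cardinal no hypothesis on the regular ultrafilter, and none on the universe, is needed (Theorem 5). Thus the second conjecture of [KSV2] holds vacuously. We also prove the first (Theorem 9), and we bring the failure of Conjectures 18 and 19 down to $\aleph_\omega$ (Theorem 8).

One implication in [KS2, Theorem 4] needs correction. Universality of all ultrapowers does not in general imply $\square^{fin}_{\lambda,D}$ (Proposition 10). We therefore prove directly the implications that we use.

We allow filters on any set $I$ of size $\lambda$, and "almost all $i$" refers to the filter at hand. A filter is regular if and only if there are finite sets $s_i\subseteq\lambda$, $i\in I$, such that each $\xi<\lambda$ lies in $s_i$ for almost all $i$. We fix such sets for each regular filter. A *tree order* on a set of ordinals is a transitive relation, contained in $<$, in which the predecessors of each point form a chain.

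**Definition 1** ([KS1], [KS2]). $\square^{fin}_{\lambda,D}$ holds if there are tree orders $\prec_i$ on $\lambda^+$ and integers $n_i$, for $i\in I$, such that:

- every point has fewer than $n_i$ predecessors in $\prec_i$;
- if $\alpha<\beta<\lambda^+$, then $\alpha\prec_i\beta$ for almost all $i$.

The sets $u^\beta_i$ of [KS2] are the sets of $\prec_i$-predecessors. It is clearly enough to find such orders on an unbounded subset of $\lambda^+$.

**Lemma 2.** *For a regular filter $D$ on $\lambda$ the following are equivalent.*

*(i) $\square^{fin}_{\lambda,D}$.*

*(ii) Whenever $M_i\equiv N_i$, $i<\lambda$, are models in a language of size $\le\lambda$, player II has a winning strategy in the Ehrenfeucht–Fraïssé game of length $\lambda^+$ on $\prod_iM_i/D$ and $\prod_iN_i/D$.*

*If $D$ is an ultrafilter, they imply:*

*(iii) $M^\lambda/D$ is $\lambda^{++}$-universal for every $M$ in a language of size $\le\lambda$.*

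**Proof.** The implications from (i) are due to Kennedy and Shelah [KS1]. Introducing a relation symbol for each formula, we may assume that the language is $\{R_\xi:\xi<\lambda\}$ and that every formula is equivalent to an atomic one.

(i)→(ii). Let $\sigma_i$ be a winning strategy for II in the game of length $n_i$ on the reducts of $M_i,N_i$ to $\{R_\xi:\xi\in s_i\}$. In round $\beta$, player II answers at coordinate $i$ by applying $\sigma_i$ to the $i$-th coordinates of the rounds $\alpha\prec_i\beta$, followed by the current move. By induction on $\beta$ this is a play according to $\sigma_i$. Any finite set of rounds is a $\prec_i$-chain for almost all $i$, so II wins.

(ii)→(iii). Given $N\equiv M$ of size $\le\lambda^+$, let player I enumerate the diagonal copy of $N$ in $N^\lambda/D$. The answers of II give an elementary embedding into $M^\lambda/D$.

(ii)→(i). Let $M$ have three sorts: $\omega$, $\lambda^+$, and the nonempty finite sequences from $\lambda^+$. Its relations are the order of $\omega$, proper end extension $\sqsubset$, "$x$ has last entry $z$", and "$x$ has length less than $n$". Let $N\succ M$ be $\lambda^+$-saturated, and let $k\in N$ be a nonstandard integer. We play against a winning strategy of II on $M^\lambda/D$ and $N^\lambda/D$, choosing representatives of the answers which lie everywhere in the correct sort.

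Player I first plays the constant $k$ and receives $n\in\omega^\lambda$. Then, for each $\beta<\lambda^+$ in turn, I makes two moves. The first is the constant $\beta$ in $M^\lambda/D$, with answer $c_\beta$. The second is a function $a_\beta\in N^\lambda$ such that, for every $i$, the sequence $a_\beta(i)$ properly extends all $a_\alpha(i)$ with $\alpha<\beta$, ends in $c_\beta(i)$, and has length less than $k-m$ for all $m<\omega$. Such a function exists by saturation. Let $u_\beta$ be the answer.

Call $\beta$ *correct at $i$* if $u_\beta(i)$ ends in $\beta$ and has length less than $n(i)$. Since II wins, for $\alpha<\beta$ and almost all $i$ both ordinals are correct at $i$ and $u_\alpha(i)\sqsubset u_\beta(i)$.

Choose an unbounded $X\subseteq\lambda^+$ such that, whenever $\beta<\beta'$ are in $X$, all entries of all the $u_\beta(i)$ are below $\beta'$. For $\alpha,\beta\in X$ put $\alpha\prec_i\beta$ if both are correct at $i$ and $u_\alpha(i)\sqsubset u_\beta(i)$. The choice of $X$ makes this imply $\alpha<\beta$. So $\prec_i$ is a tree order with at most $n(i)$ predecessors to each point, and (i) follows. $\Box$

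Our starting point is a system of trees which are small but need not have finite height.

**Definition 3.** A *tree filtration* of $\lambda^+$ is an increasing sequence $\langle<_\xi:\xi<\lambda\rangle$ of tree orders on $\lambda^+$, with union $<$, such that every point has fewer than $\lambda$ predecessors in each $<_\xi$.

This is a weak form of the principle $\mathcal S_\lambda$ of [S2] and [KS1]. The next lemma is known, for instance from Todorcevic's subadditive $\rho$-functions [T]. We include the short proof.

**Lemma 4.** *If $\lambda$ is regular, or if $\square_\lambda$ holds, then $\lambda^+$ has a tree filtration.*

**Proof.** We define $u^\beta_\xi=\{\alpha:\alpha<_\xi\beta\}$ by induction on $\beta$. At stage $\beta$ we choose $<_\xi$-chains $J_\xi\subseteq\beta$, increasing with $\xi$, whose union is cofinal in $\beta$, and we put
$$u^\beta_\xi=\bigcup_{\alpha\in J_\xi}\bigl(u^\alpha_\xi\cup\{\alpha\}\bigr).$$
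This takes care of everything except the size of $u^\beta_\xi$. For $\beta=0$ let $J_\xi=\emptyset$, and for $\beta=\alpha+1$ let $J_\xi=\{\alpha\}$. Now let $\beta$ be a limit ordinal.

Suppose $\lambda$ is regular. Fix an increasing cofinal sequence $\langle\beta_\eta:\eta<\mathrm{cf}(\beta)\rangle$ and let
$$J_\xi=\{\beta_\eta:\eta\le\xi\text{ and }\{\beta_\zeta:\zeta\le\eta\}\text{ is a }{<_\xi}\text{-chain}\}.$$
By regularity every $\beta_\eta$ lies in some $J_\xi$, and $|u^\beta_\xi|<\lambda$.

Suppose $\lambda$ is singular and $\langle C_\beta\rangle$ is a $\square_\lambda$-sequence. Let $C'_\beta$ be the set of limit points of $C_\beta$ below $\beta$. We maintain that $|u^\beta_\xi|\le|\xi|+\aleph_0$, and that $\alpha<_\xi\beta$ whenever $\alpha\in C'_\beta$ and $\mathrm{otp}(C_\alpha)\le\xi$.

If $C'_\beta$ is cofinal in $\beta$, take $J_\xi=\{\alpha\in C'_\beta:\mathrm{otp}(C_\alpha)\le\xi\}$. This is a chain by the induction hypothesis. Otherwise $\mathrm{cf}(\beta)=\omega$, and we use the displayed definition of $J_\xi$, with $\beta_0=\max C'_\beta$ if $C'_\beta\neq\emptyset$. As $\beta_0\in J_\xi$ for all $\xi$, the induction hypothesis is preserved. $\Box$

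We come to the main result.

**Theorem 5.** *Let $\lambda$ be an infinite regular cardinal or, more generally, any infinite cardinal such that $\lambda^+$ has a tree filtration. Then every regular ultrafilter $D$ on $\lambda$ satisfies $\square^{fin}_{\lambda,D}$, and hence all of (i)–(iii) of Lemma 2.*

**Proof.** Fix a tree filtration. Let $h_\xi(\alpha)<\lambda$ be the order type of the set of $<_\xi$-predecessors of $\alpha$. For $i<\lambda$ define
$$v_i(\alpha,\xi)=|s_i\cap h_\xi(\alpha)|\qquad(\xi\in s_i),$$
$$d_i(\alpha,\beta)=\max\bigl(\{0\}\cup\{\xi\in s_i:v_i(\alpha,\xi)\ne v_i(\beta,\xi)\}\bigr).$$
These functions have three properties.

1. If $\alpha\le_\xi\beta$, then $v_i(\alpha,\eta)\le v_i(\beta,\eta)$ for all $\eta\in s_i\setminus\xi$.
2. If $\alpha\le_\xi\alpha'\le_\xi\beta'\le_\xi\beta$, then $d_i(\alpha',\beta')\le\max\{\xi,d_i(\alpha,\beta)\}$.
3. If $\alpha<\beta$ and $\xi<\lambda$, then $d_i(\alpha,\beta)>\xi$ for almost all $i$.

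Property (1) holds because the orders increase with $\xi$. For (2), if $\eta=d_i(\alpha',\beta')>\xi$, then
$$v_i(\alpha,\eta)\le v_i(\alpha',\eta)<v_i(\beta',\eta)\le v_i(\beta,\eta).$$
For (3), choose $\eta>\xi$ with $\alpha<_\eta\beta$. Then $h_\eta(\alpha)<h_\eta(\beta)$, and for almost all $i$ both $\eta$ and $h_\eta(\alpha)$ belong to $s_i$.

Let $d(\alpha,\beta)$ be the class of $\langle d_i(\alpha,\beta):i<\lambda\rangle$ in the linear order $(\lambda,<)^\lambda/D$. Call an element of this order *large* if it is above all constants. By (3), $d(\alpha,\beta)$ is large when $\alpha<\beta$. From (2) and (3) we get:

4. If $\alpha\le\alpha'<\beta'\le\beta$, then $d(\alpha',\beta')\le d(\alpha,\beta)$.

From now on we use only (1)–(4), the bound $v_i\le|s_i|$, and the fact that the $<_\xi$ are increasing tree orders with union $<$. All of this survives if we restrict to an unbounded subset of $\lambda^+$ and relabel it increasingly by $\lambda^+$.

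**Case 1.** *There is a large $f/D$ such that for every $\alpha$ some $\beta>\alpha$ satisfies $d(\alpha,\beta)\ge f/D$.*

After restricting and relabelling, we may assume $d(\alpha,\alpha+1)\ge f/D$ for every $\alpha$. We may also assume $f(i)>0$ for every $i$. Define
$$\alpha\prec_i\beta\iff \alpha<_{f(i)}\alpha+1\le_{f(i)}\beta\ \text{ and }\ d_i(\alpha,\alpha+1)\ge f(i).$$
This relation is transitive. If $\alpha<\beta$ are both $\prec_i\gamma$, then $\alpha+1$ and $\beta$ are both $\le_{f(i)}\gamma$. Hence $\alpha+1\le_{f(i)}\beta$, and so $\alpha\prec_i\beta$. Thus $\prec_i$ is a tree order. Since $f/D$ is large, any given $\alpha<\beta$ satisfy $\alpha\prec_i\beta$ for almost all $i$.

To bound the height, put
$$w_i(\alpha)=\sum_{\eta\in s_i\setminus f(i)}v_i(\alpha,\eta)\le|s_i|^2.$$
If $\alpha\prec_i\beta$, then (1) gives $w_i(\alpha)<w_i(\alpha+1)\le w_i(\beta)$. So each point has at most $|s_i|^2$ predecessors.

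**Case 2.** *Otherwise.*

Since $D$ is an ultrafilter, for every large $x$ there is $\alpha$ such that $d(\alpha,\beta)<x$ for all $\beta>\alpha$. By (4), every larger $\alpha$ has the same property.

We choose an increasing sequence $\langle\alpha_\epsilon:\epsilon<\lambda^+\rangle$. Given $\alpha_\epsilon$, apply the above to $x=d(\alpha_\epsilon,\alpha_\epsilon+1)$. This gives $\alpha_{\epsilon+1}>\alpha_\epsilon$ such that
$$d(\alpha_{\epsilon+1},\beta)<x\le d(\alpha_\epsilon,\alpha_{\epsilon+1})\qquad\text{for all }\beta\ge\alpha_{\epsilon+1}.$$
After relabelling we therefore have:

5. If $\alpha<\beta$, then $d(\alpha+1,\beta)<d(\alpha,\alpha+1)$.

Each ordinal now gets its own threshold $m_i(\alpha)=d_i(\alpha,\alpha+1)$. Write $\alpha\lhd_i\beta$ if the following hold:

- (a) $\alpha<_{m_i(\beta)}\alpha+1\le_{m_i(\beta)}\beta$;
- (b) $m_i(\beta)<m_i(\alpha)$;
- (c) $d_i(\alpha+1,\beta)<m_i(\alpha)$.

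Any given $\alpha<\beta$ satisfy $\alpha\lhd_i\beta$ for almost all $i$. Indeed (a) follows from (3), and (c) from (5). Clause (b) follows from
$$d(\beta,\beta+1)\le d(\alpha+1,\beta+1)<d(\alpha,\alpha+1).$$

**Claim.** *If $\alpha<\beta$, $\alpha\lhd_i\gamma$ and $\beta\lhd_i\gamma$, then $\alpha\lhd_i\beta$.*

**Proof of Claim.** Let $\xi=m_i(\gamma)$. Both $\alpha+1$ and $\beta$ are $\le_\xi\gamma$, so
$$\alpha<_\xi\alpha+1\le_\xi\beta<_\xi\beta+1\le_\xi\gamma.$$
As $\xi<m_i(\beta)$, this gives (a) for the pair $\alpha,\beta$. By (2), both $m_i(\beta)=d_i(\beta,\beta+1)$ and $d_i(\alpha+1,\beta)$ are at most $\max\{\xi,d_i(\alpha+1,\gamma)\}$. This maximum is less than $m_i(\alpha)$, because $\alpha\lhd_i\gamma$. So (b) and (c) hold as well, and the Claim is proved.

Let $\prec_i$ be the transitive closure of $\lhd_i$. By the Claim and (b), the function $m_i$ is strictly decreasing on $\{\alpha:\alpha\lhd_i\gamma\}$, so this set is finite. If it is nonempty, let $\beta$ be its largest element. The Claim shows that
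$$\{\alpha:\alpha\prec_i\gamma\}=\{\alpha:\alpha\prec_i\beta\}\cup\{\beta\}.$$
By induction on $\gamma$, the relation $\prec_i$ is a tree order. The function $m_i$ strictly decreases along $\prec_i$ and takes its values in $s_i\cup\{0\}$. Hence each point has at most $|s_i|$ predecessors.

In both cases the orders $\prec_i$ witness $\square^{fin}_{\lambda,D}$. $\Box$

**Corollary 6.** *Suppose that $\lambda$ is regular or that $\square_\lambda$ holds. Then Conjecture 19 is true at $\lambda$. If also $2^\lambda=\lambda^+$, then Conjecture 18 is true at $\lambda$. In fact $\prod_iM_i/D\cong\prod_iN_i/D$ for every regular ultrafilter $D$ on $\lambda$ and all $M_i\equiv N_i$ of size $\le\lambda^+$ in a language of size $\le\lambda$.*

**Proof.** Apply Lemma 4 and Theorem 5. If $2^\lambda=\lambda^+$, both ultraproducts have size at most $\lambda^+$, so player I can enumerate both during the game. $\Box$

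For example, both conjectures hold at $\aleph_1$ in Mitchell's model, although the transfer principle fails there. The assumption $2^\lambda=\lambda^+$ cannot simply be omitted, since Conjecture 18 can fail at $\lambda=\aleph_0$ [S3].

We next show that some hypothesis is needed at singular cardinals. For $\lambda$ singular of cofinality $\kappa$, consider the following variant of Shelah's principle $\mathrm{ADS}_\lambda$ (see [CFM]).

> $(*)_\lambda$ There are functions $g_\xi:\lambda^+\to\lambda$, $\xi<\kappa$, such that every $\gamma<\lambda^+$ is a union $\bigcup_{\xi<\kappa}b_\xi$ with each $g_\xi$ one-to-one on $b_\xi$.

As in [KSV1], our ultrafilters are sums. Given ultrafilters $D_\xi$ on disjoint sets $I_\xi$ and an ultrafilter $E$ on the set of indices, $\sum_ED_\xi$ consists of the sets $A\subseteq\bigcup_\xi I_\xi$ with $\{\xi:A\cap I_\xi\in D_\xi\}\in E$.

**Lemma 7.** *Let $\lambda$ be a singular strong limit cardinal at which $(*)_\lambda$ fails. There are a regular ultrafilter $D$ on $\lambda$ and models $M\equiv N$ of size $\lambda$, in a language of size $\lambda$, such that $M^\lambda/D$ is neither $\lambda^{++}$-universal nor isomorphic to $N^\lambda/D$.*

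**Proof.** Let $\langle\lambda_\xi:\xi<\kappa\rangle$ be an increasing sequence of cardinals $\ge\kappa$, cofinal in $\lambda$. Let $D_\xi$ be a regular $\lambda_\xi^+$-good ultrafilter on a set $I_\xi$ of size $\lambda_\xi$ [CK, §6.1]. Let $E$ be a uniform ultrafilter on $\kappa$. Then $D=\sum_ED_\xi$ is regular on a set $I$ of size $\lambda$.

The models have three sorts: *labels*, *points* and *codes*. The labels are the elements of $\lambda$, each named by a constant. The codes are the finite one-to-one partial functions from labels to points, and $R(c,l,p)$ means $c(l)=p$. Let $M$ have $\aleph_0$ points, and let $N\supseteq M$ have $\lambda$ points. Permuting the points and applying the Tarski–Vaught test shows $M\prec N$.

Put $M_\xi=M^{I_\xi}/D_\xi$ and $N_\xi=N^{I_\xi}/D_\xi$. Then $M^I/D\cong\prod_\xi M_\xi/E$, and likewise for $N$. Fix injections $e_\gamma:\gamma\to\lambda$ for $\gamma<\lambda^+$.

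By regularity $N_\xi$ has $\lambda^{\lambda_\xi}\ge\lambda^+$ points [CK, §4.3]. Choose distinct points $a_\alpha(\xi)$, $\alpha<\lambda^+$. For each $\gamma$ the type
$$\{R(x,e_\gamma(\alpha),a_\alpha(\xi)):\alpha<\gamma,\ e_\gamma(\alpha)<\lambda_\xi\}$$
is finitely satisfiable and has size at most $\lambda_\xi$. By goodness it is realized in $N_\xi$. Hence $N^I/D$ contains points $a_\alpha$ and codes $c_\gamma$ such that
$$R(c_\gamma,e_\gamma(\alpha),a_\alpha)\qquad(\alpha<\gamma<\lambda^+).$$

If $M^I/D$ were $\lambda^{++}$-universal, or isomorphic to $N^I/D$, it would contain such elements too. Represent them by sequences $\langle g_\xi(\alpha):\xi<\kappa\rangle$ of points and $\langle c_\gamma(\xi):\xi<\kappa\rangle$ of codes. The model $M_\xi$ has at most $2^{\lambda_\xi}<\lambda$ points, so we may regard $g_\xi$ as a function into $\lambda$. For each $\gamma$ the sets
$$b_\xi=\{\alpha<\gamma:M_\xi\models R(c_\gamma(\xi),e_\gamma(\alpha),g_\xi(\alpha))\}$$
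cover $\gamma$. Since codes are one-to-one, $g_\xi$ is one-to-one on $b_\xi$. This gives $(*)_\lambda$, a contradiction. $\Box$

The principle $(*)_\lambda$ fails if $\lambda^+$ carries a uniform $\kappa^+$-complete ultrafilter. Indeed, the limits of the sets $b_\xi$ along that ultrafilter would cover $\lambda^+$, and one of them would inject into $\lambda$. So Lemma 7 recovers the model theoretic conclusions of [KSV1] at strong limit cardinals. A standard generic version of this argument reaches small cardinals.

**Theorem 8.** *Assume GCH. Let $\mu$ be regular and let $\chi>\mu$ be supercompact. In the extension by $\mathrm{Col}(\mu^+,{<}\chi)$, GCH holds, and Conjectures 18 and 19 both fail at every singular $\lambda>\mu$ of cofinality at most $\mu$. In particular, taking $\mu=\aleph_0$, they both fail at $\aleph_\omega$.*

**Proof.** Let $G$ be generic. The collapse preserves GCH and makes $\chi=\mu^{++}$, so $\lambda>\chi$. By Lemma 7 it suffices to refute $(*)_\lambda$ in $V[G]$. Suppose $\langle g_\xi:\xi<\kappa\rangle$ witnesses it.

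Let $j$ be a $\lambda^+$-supercompactness embedding with critical point $\chi$. It lifts to $V[G]$ after forcing with the tail $\mathbb Q$ of $j(\mathrm{Col}(\mu^+,{<}\chi))$, which is $\mu^+$-closed in $V[G]$. We have $j(\kappa)=\kappa$ and $\sup j''\lambda^+<j(\lambda^+)$. Apply $j((*)_\lambda)$ to this supremum and pull back by $j$. We obtain $\mathbb Q$-names $\dot b_\xi$ for sets which are forced to cover $(\lambda^+)^{V[G]}$, with $g_\xi$ one-to-one on $\dot b_\xi$.

Work in $V[G]$. As $\lambda^{<\kappa}=\lambda$, there is $X\prec H(\theta)$ of size $\lambda$, with $\theta$ large, which includes $\lambda$, contains all these objects, and is closed under sequences of length less than $\kappa$. Fix $\alpha^*\in\lambda^+\setminus X$. We build a decreasing sequence $\langle q_\xi:\xi<\kappa\rangle$ in $\mathbb Q\cap X$ such that $q_{\xi+1}\Vdash\alpha^*\notin\dot b_\xi$. Limit stages are handled by the closure of $X$ and $\mathbb Q$.

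Given $q_\xi$, let $\nu=g_\xi(\alpha^*)$, which belongs to $X$. Suppose there are $q\le q_\xi$ and $\alpha$ with $g_\xi(\alpha)=\nu$ and $q\Vdash\alpha\in\dot b_\xi$. Choose them in $X$. Then $\alpha\ne\alpha^*$, so $q_{\xi+1}=q$ works. If there are none, then $q_{\xi+1}=q_\xi$ works.

A lower bound of the whole sequence forces $\alpha^*$ out of every $\dot b_\xi$, a contradiction. $\Box$

Theorem 5 also needs $D$ to be an ultrafilter. The following proves Conjecture 1 of [KSV2].

**Theorem 9.** *Let $\chi$ be Mahlo. After Mitchell's forcing making $\chi=\aleph_2$, the principle $\square^{fin}_{\aleph_1,D}$ fails for every regular filter $D$ on $\omega_1$ generated by $\aleph_1$ sets.*

**Proof.** We use the following standard properties of the Mitchell extension $V[G]$; see [M] and [A]. The forcing preserves $\omega_1$ and is $\chi$-c.c. For inaccessible $\delta<\chi$, the intermediate model $V[G_\delta]$ satisfies $\delta=\omega_2$. It also satisfies $\mathfrak d>\aleph_1$, since Cohen reals are added cofinally often below $\delta$. Finally, $V[G]$ is contained in an extension of $V[G_\delta]$ by $\mathbb Q\times\mathbb C$, where $\mathbb Q$ is countably closed in $V[G_\delta]$ and $\mathbb C$ adds Cohen reals.

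Suppose the orders $\prec_i$ witness the principle and the sets $B_\xi$, $\xi<\omega_1$, generate $D$. For $p\in P=[\omega_1]^{<\omega}$, let $\alpha<_p\beta$ mean that $\alpha\prec_i\beta$ for all $i\in\bigcap_{\xi\in p}B_\xi$. These are tree orders with finite predecessor sets. They increase with $p$, and their union is $<$. By the chain condition and Mahloness, their restriction to some inaccessible $\delta<\chi$ belongs to $V[G_\delta]$.

By a *thread* we mean an unbounded $Y\subseteq\delta$ together with $t:Y\to P$ such that $\gamma<_{t(\gamma)\cup t(\gamma')}\gamma'$ for all $\gamma<\gamma'$ in $Y$. There is a thread in $V[G]$: take $Y=\delta$ and choose $t(\gamma)$ with $\gamma<_{t(\gamma)}\delta$.

Then there is already a thread after forcing with $\mathbb Q$ over $V[G_\delta]$. In that extension $\mathrm{cf}(\delta)$ is uncountable. Take a cofinal sequence of $\mathrm{cf}(\delta)$ ordinals, each with a Cohen condition forcing it into a fixed name for a thread and deciding its value under $t$. By the $\Delta$-system lemma, cofinally many of these conditions are pairwise compatible. The corresponding ordinals and values form a thread.

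Now work in $V[G_\delta]$, and let $q_\emptyset\in\mathbb Q$ force that $(\dot Y,\dot t)$ is a thread. We use a tree of conditions, as in Silver's branch lemma. Below any $q\le q_\emptyset$, there are $\aleph_2$ ordinals which can be forced into $\dot Y$, while $|P|=\aleph_1$. So for $\sigma\in\omega^{<\omega}$ we can recursively choose $p_\sigma\in P$, distinct ordinals $\gamma_{\sigma^\frown n}$ for $n<\omega$, and conditions $q_{\sigma^\frown n}\le q_\sigma$ such that
$$q_{\sigma^\frown n}\Vdash \gamma_{\sigma^\frown n}\in\dot Y\ \text{ and }\ \dot t(\gamma_{\sigma^\frown n})=p_\sigma .$$
Let $\gamma^*<\delta$ be above all these ordinals.

For $x\in\omega^\omega$, take a lower bound of the $q_{x\restriction k}$ which forces some $\gamma>\gamma^*$ into $\dot Y$ and decides $\dot t(\gamma)$. Choose $r\in P$ including that value, with $\gamma^*<_r\gamma$. Both $\gamma_{x\restriction(k+1)}$ and $\gamma^*$ precede $\gamma$ in the tree order indexed by $p_{x\restriction k}\cup r$. Hence
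$$\gamma_{x\restriction(k+1)}<_{p_{x\restriction k}\cup r}\gamma^*\qquad\text{for all }k<\omega.$$

Predecessor sets are finite. So for fixed $r$, the $x$ satisfying this condition are the branches of a finitely branching tree. Thus $\omega^\omega$ is a union of $\aleph_1$ compact sets, contradicting $\mathfrak d>\aleph_1$. $\Box$

We return to the implication from universality to $\square^{fin}_{\lambda,D}$ asserted in [KS2, Theorem 4]. The verification of coherence there passes from the existence of some function symbol linking two elements to the claim that a prescribed symbol links them. This step cannot be repaired in general.

**Proposition 10.** *Suppose $\chi$ is strongly compact, $\lambda=\chi^{+\omega}$ and $2^\chi=2^{\lambda^+}$. Then some regular ultrafilter on $\lambda$ satisfies (iii) of Lemma 2 but not (i).*

The hypothesis is obtained by adding $2^{\lambda^+}$ Cohen subsets to an indestructibly supercompact $\chi$ [L].

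**Proof.** We first use independence, in the spirit of [S1], to build an auxiliary ultrafilter. List, up to isomorphism, all pairs $M\equiv N$ in finite languages with $M$ on $\omega$ and $|N|\le\lambda^+$. Let $X$ be the disjoint union of the universes of the models $N$ in the list. Then $|X|\le2^\chi$, so by the Hewitt–Marczewski–Pondiczery theorem the product space $\omega^X$ has a dense subset $J$ of size at most $\chi$.

For each listed pair and each formula with $N\models\varphi(\bar a)$, consider the open set $\{x\in\omega^X:M\models\varphi(x(\bar a))\}$. These sets have the finite intersection property, so their traces on $J$ lie in an ultrafilter $U$. For each listed pair, $a\mapsto\langle x(a):x\in J\rangle/U$ embeds $N$ elementarily into $M^J/U$. By the Löwenheim–Skolem theorem, $M^J/U$ is $\lambda^{++}$-universal for every $M$ in a finite language.

Let $F=\sum_EF_n$, where $E$ is nonprincipal on $\omega$ and $F_n$ is a regular ultrafilter on a set $I_n$ of size $\chi^{+n}$. Then $F$ is regular on $I=\bigcup_nI_n$. Let $D$ consist of the sets $A\subseteq I\times J$ with
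$$\{i:\{x:(i,x)\in A\}\in U\}\in F.$$
This is a regular ultrafilter on a set of size $\lambda$, and $M^{I\times J}/D\cong(M^J/U)^I/F$.

Let $N\equiv M$ have size at most $\lambda^+$, in a language whose symbols are indexed by $\lambda$. For each $i\in I$ choose $\pi_i:N\to M^J/U$ which is elementary for the symbols with indices in $s_i$. Then $a\mapsto\langle\pi_i(a):i\in I\rangle/F$ is elementary. So (iii) holds.

On the other hand, $D=\sum_ED_n$ for ultrafilters $D_n$ on $I_n\times J$. Suppose orders $\prec_y$ witness (i). Put $\alpha<_n\beta$ if $\alpha\prec_y\beta$ for $D_n$-almost all $y$. Each $<_n$ is a tree order in which every point has at most $\chi^{+n}$ predecessors, and the union of these orders is $<$.

Let $W$ be a uniform countably complete ultrafilter on $\lambda^+$. For every $\alpha$ there is $n$ with $\{\beta:\alpha<_n\beta\}\in W$, and one $n$ works for $\lambda^+$ many $\alpha$. Any two of these have a common $<_n$-successor, so they form a $<_n$-chain of size $\lambda^+$. This contradicts the bound on predecessors. $\Box$

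Conjecture 19 is thus decided at regular cardinals, but our results do not characterize the singular cardinals at which it holds. For singular strong limit $\lambda$, it follows from the existence of a tree filtration of $\lambda^+$, and it implies $(*)_\lambda$. We do not know whether either implication can be reversed.
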